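\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\lam}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\widetilde}
\newcommand{\ula}{{\underline{\lambda}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
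\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Generic global regularity for wave maps]{Generic global regularity for equivariant wave maps in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study energy critical wave maps $\R^{1+2}\to\Sp^2$ in the $k$-equivariant (corotational) class, with $k\ge3$. Large solutions can blow up in finite time, and blow-up is known to occur on sets of data that are open in $H^2$.

We prove that no blow-up is stable in the energy space. In every topological sector, and with no restriction on the energy, the data whose solutions exist for all time form a dense $G_\delta$ set. We also determine the closure of the set of blow-up data: it consists of all data whose solutions do not scatter. Both results rest on a cubic effect, by which an arbitrarily small incoming wave can push a concentrated bubble either inwards or outwards.
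\end{abstract}

\maketitle

\section{Introduction}

A wave map $\Psi:\R^{1+2}\to\Sp^2$ is a formal critical point of the action $\int(|\nabla\Psi|^2-|\p_t\Psi|^2)\ud x\ud t$. We work with $k$-equivariant, or $k$-corotational, maps
\[
\Psi(t,r,\theta)=(\sin u(t,r)\cos k\theta,\ \sin u(t,r)\sin k\theta,\ \cos u(t,r)),
\]
for which the Cauchy problem becomes
\begin{equation}\label{eq:wm}
\p_t^2u-\p_r^2u-\frac1r\p_ru+k^2\frac{\sin2u}{2r^2}=0,\qquad \bs u(0)=\bs u_0=(u_0,\dot u_0).
\end{equation}
Here $\bs u=(u,\p_tu)$. The energy
\[
\E(\bs u)=\pi\int_0^\infty\Big((\p_tu)^2+(\p_ru)^2+k^2\frac{\sin^2u}{r^2}\Big)r\ud r
\]
is conserved. It is also unchanged by the scaling symmetry $u(t,r)\mapsto u(t/\lam,r/\lam)$.

Finite energy data split into sectors $\HH_{m,n}$, $m,n\in\Z$, defined by $u_0(0)=m\pi$ and $u_0(\infty)=n\pi$. Each sector is preserved by the flow and is an affine space over the Hilbert space $\HH=H\times L^2$, where
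\[
\|\bs h\|_{\HH}^2=\|h\|_H^2+\|\dot h\|_{L^2}^2=\int_0^\infty\Big((\p_rh)^2+k^2\frac{h^2}{r^2}+\dot h^2\Big)r\ud r .
\]
Topological notions always refer to this norm, unless we say otherwise. We write $T_+(\bs u_0)\in(0,\infty]$ for the forward time of existence. Up to symmetries, the only nonconstant stationary solution of finite energy is the harmonic map $Q(r)=2\arctan(r^k)$. We put $\bs Q=(Q,0)$ and $Q_\lam(r)=Q(r/\lam)$, and recall that $\E(\bs Q)=4\pi k$.

\subsection{Threshold theorems and bubbling}
Solutions in $\HH_{0,0}$ with energy below $2\E(\bs Q)$ are global and scatter \cite{CKLS}. At the threshold $\E=2\E(\bs Q)$, Jendrej \cite{J19} constructed a two-bubble solution. Jendrej and Lawrie showed that for $k\ge2$ all threshold solutions are global \cite{JL1}, and that for $k\ge4$ the two-bubble is, up to symmetries, the only one that fails to scatter \cite{JL2}. At arbitrary energy, every solution resolves into harmonic maps and radiation. This was proved by Jendrej and Lawrie \cite{JL3}, after work of C\^ote \cite{Cote15}, Jia and Kenig \cite{JiaK}, and Duyckaerts, Kenig, Martel and Merle \cite{DKMM}.

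Many of the scenarios allowed by soliton resolution do occur. Solutions that blow up in finite time were constructed by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}. Towers with any number of bubbles form in finite time for $k=2$ \cite{JK,KP} and in infinite time for $k\ge3$ \cite{HK}. The relation between a singularity and its radiation is studied in \cite{JLR,JYZ}.

It remains to say which behavior is typical. The known results point towards blow-up. The singularities of \cite{RS,RR} arise from sets of data that are open in spaces of $H^2$ type, and those of \cite{KST} persist under suitable regular perturbations \cite{KM}. These theorems use norms stronger than the energy norm. In the energy space, where the threshold theorems and soliton resolution are set, the harmonic map is known to be unstable \cite{Cote05,RS}. To our knowledge it was not known whether the set of blow-up data has an interior point there.

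\subsection{Main result: generic wave maps are global}
For $k\ge3$ it has none.

\begin{thm}[Generic global regularity]\label{t:main}
Let $k\ge3$ and $m,n\in\Z$. The data in $\HH_{m,n}$ whose solutions to \eqref{eq:wm} exist for all $t\in\R$ form a dense $G_\delta$ subset of $\HH_{m,n}$.

Moreover, let $\bs u_0\in\HH_{m,n}$, $0<s<T_+(\bs u_0)$ and $\eps>0$. Then there is a smooth $\bs h\in\HH$, supported in $\{r>s\}$, such that $\|\bs h\|_{\HH}<\eps$ and $T_+(\bs u_0+\bs h)=\infty$.
\end{thm}

The blow-up set is therefore meager. It nevertheless accumulates at every point where the stability of scattering does not prevent it from doing so.

\begin{thm}[The closure of the blow-up set]\label{t:closure}
Let $k\ge3$ and $m,n\in\Z$. The closure of $\{T_+<\infty\}$ in $\HH_{m,n}$ is the set of data whose solutions do not scatter in forward time. In particular, blow-up data are dense in $\HH_{m,n}$ if $m\ne n$.
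\end{thm}

Together the two theorems show that a generic solution with $m\neq n$ concentrates in infinite time, faster than any given rate.

\begin{cor}\label{c:fast}
Let $k\ge3$, $m\ne n$, and let $\phi:[0,\infty)\to(0,\infty)$ be continuous. For data in a dense $G_\delta$ subset of $\HH_{m,n}$, the solution is global and the scale $\lam_1(t)$ of its innermost bubble satisfies $\liminf_{t\to\infty}\lam_1(t)/\phi(t)=0$.
\end{cor}

\begin{rem}[Stable blow-up]
Theorem~\ref{t:main} applies to the solutions of \cite{RS,RR} with $k\ge3$. There is no conflict with their stability. Our perturbations have small energy, but they have high frequency and are large in $H^2$.
\end{rem}

\begin{rem}[The threshold two-bubble]
By Theorem~\ref{t:closure}, the two-bubble of \cite{J19,JL2} is a limit of solutions that blow up in finite time. Slightly reducing its velocity at one time lowers the energy below $2\E(\bs Q)$, so it is also a limit of scattering solutions. It thus lies on the common boundary of the two regimes.
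\end{rem}

\begin{rem}[Instability of singularities in other settings]
Krieger and Nahas \cite{KN} proved that certain type II blow-up solutions of the focusing critical wave equation are unstable in the energy space. The ground state of that equation has an exponentially unstable mode, whereas $Q$ has none. Theorem~\ref{t:main} is closer in spirit to Christodoulou's theorem \cite{Chr99}, in which naked singularities are destroyed by rough perturbations placed outside their past light cone.
\end{rem}

\begin{rem}[What is not proved]
We make no claim for $k=1,2$. The restriction $k\ge3$ enters the basic mechanism, as explained below. We also leave open whether scattering data are dense in $\HH_{0,0}$.
\end{rem}

\subsection{An outline of the proof: steering a bubble}
Suppose that a bubble of small scale $\lam$ sits at the center of a regular wave $U$ of unit scale, with $U(t,r)\approx q(t)r^k$ near $r=0$. Formally,
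\begin{equation}\label{eq:formal}
\lam'=-b,\qquad b'=c_k\,q(t)\lam^{k-1}.
\end{equation}
Laws of this kind underlie \cite{J19,JL1,JLR}. For a free wave $\int q\ud t=0$, so at linear order a passing wave leaves no net impulse. Our starting observation is that a suitable \emph{nonlinear} wave of amplitude $\al$ satisfies
\[
\int_\R q\ud t=\gamma\al^3+O(|\al|^5),\qquad\gamma>0 .
\]
The impulse it delivers has size $\al^3\lam^{k-1}$, and its sign is that of $\al$. The competing quadratic effects have size $\al^2\lam^{2k-3}$. They are negligible as $\lam\to0$ exactly when $k\ge3$. We place such a pulse in the initial data, at high frequency, so that it focuses on the innermost bubble at a late time (Proposition~\ref{p:kick}).

We must then follow the bubble through arbitrarily many scales, in the presence of outer bubbles and of rough outgoing radiation. This is done with a local law of inertia (Proposition~\ref{p:inertia}). If the data on the relevant incoming light rays are regular at a scale $\ell\gg\lam$, then the bubble moves with nearly constant velocity for a time $\ell$. The proof is an energy--Morawetz estimate for the variable $v=\p_ru-kr^{-1}\sin u$. The repulsive structure behind it was exploited, at the linearized level, by Rodnianski and Sterbenz \cite{RS}; see also \cite{RR,HK}. Nonlinear variables like $v$ are familiar from the study of Schr\"odinger maps \cite{GKT}.

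After an inward push, the law of inertia makes the innermost bubble collapse by itself (Proposition~\ref{p:collapse}). Between an inward and an outward push there is one after which the bubble stays very small and does not collapse. We find it by shooting, a device used for unstable modes in \cite{CMM,HK}. This carries the solution past any one-bubble singularity, for as long as the radiation remains regular (Proposition~\ref{p:hold}). The radiation has less energy than the solution, so an induction on the energy completes the proof.

\section{Preliminaries}
From now on $k\ge3$. We write $\ang{f\mid g}=\int_0^\infty fg\,r\ud r$, and $L^2$ refers to the measure $r\ud r$ unless another is indicated. We set
\[
f_\ula(r)=\lam^{-1}f(r/\lam),\quad \Lambda_0=1+r\p_r,\quad \p_\pm=\p_t\pm\p_r,\quad \LL_0=-\p_r^2-\frac1r\p_r+\frac{k^2}{r^2},
\]
and $\ang t=(1+t^2)^{1/2}$. Equation \eqref{eq:wm} is invariant under $u\mapsto\pm u+m\pi$.

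\subsection{The Cauchy problem}
We use the standard local theory \cite{STZ92,STZ94,ShSt}; see also \cite[Section 2]{JL3}. Each $\bs u_0\in\HH_{m,n}$ generates a unique maximal solution, continuous with values in $\HH_{m,n}$. The sets $\{T_+>T\}$ are open, and on them the solution in $C([0,T];\HH_{m,n})$ depends continuously on the data. Smooth data, for which $r^{-k}(u_0-m\pi)$ and $r^{-k}\dot u_0$ are smooth and even in $r$, give smooth solutions. If two sets of data agree on $(0,s)$, the solutions agree for $t+r<s$ while both exist. Where $r$ is bounded below, \eqref{eq:wm} is a one-dimensional wave equation with a globally Lipschitz nonlinearity.

\begin{thm}[Soliton resolution {\cite[Theorem 1 and Section 1.3]{JL3}}]\label{t:sr}
Let $\bs u$ be a solution in $\HH_{m,n}$. There are $N\ge0$, signs $\iota_i$ and scales $\lam_i(t)$ such that, as $t\to T_+$,
\[
\Big\|\bs u(t)-\bs u^*(t)-\sum_{i=1}^N\iota_i(Q_{\lam_i(t)}-\pi,0)\Big\|_{\HH}+\sum_{i=1}^N\frac{\lam_i(t)}{\lam_{i+1}(t)}\to0 .
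\]
If $T_+=\infty$, then $\lam_{N+1}=t$ and $u^*-n\pi$ is a finite energy solution of $(\p_t^2+\LL_0)h=0$. If $T_+<\infty$, then $N\ge1$, $\lam_{N+1}=T_+-t$, and $\bs u^*$ solves \eqref{eq:wm} on an open interval containing $T_+$. In this case $\bs u=\bs u^*$ for $r>T_+-t$, and $\E(\bs u)=N\E(\bs Q)+\E(\bs u^*)$. In both cases the energy of $\bs u^*(t)$ in $\{r\le\lam_{N+1}(t)/2\}$ tends to zero.
\end{thm}

We call $\bs u^*$ the radiation and $N$ the number of bubbles. The solution \emph{scatters} in forward time if $N=0$. By the small data theory \cite[Lemma 2.8]{JL3}, applied from a large time on, all data near scattering data have $T_+=\infty$.

By Theorem~\ref{t:sr}, blow-up at time $T$ produces points $(t,r)\to(T,0)$ with $t+r<T$ and $|u-m\pi|=\pi/2$. A solution that is regular at time $T$ has no such points. Consequently,
\begin{equation}\label{eq:causal}
\text{data that agree on }(0,s)\text{ have the same value of }\min(T_+,s).
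\end{equation}

We need uniqueness for certain weak limits of solutions.

\begin{lem}\label{l:unique}
There is $a_1>0$ with the following property. Let $u_1,u_2$ solve \eqref{eq:wm} in distributions on a bounded time interval $(t_0,t_1)$ for $r>0$, with bounded energy and the same Cauchy data at $t_0$. Suppose that for some $\delta>0$, at each point with $r<\delta$, either $u_1=u_2$ or $\max_i|u_i-\pi|\le a_1$. Then $u_1=u_2$.
\end{lem}

\begin{proof}
The difference $h=u_1-u_2$ is bounded in $L^2$, by integration in time, and $|h|\lesssim|\sin u_1|+|\sin u_2|$ for $r<\delta$. So $(h,\p_th)$ is bounded in $\HH$. It solves
\[
\p_t^2h+\LL_0h=r^{-2}\Pi h,
\]
with a potential satisfying $|\Pi|\le2k^2$ everywhere and $|\Pi|\le2k^2a_1^2$ for $r<\delta$. Extend $\Pi$ by zero, and $h$ as a free wave, for $t>t_1$.

The operator $\LL_0$ is unitarily equivalent to the radial Laplacian on $\R^{2k+2}$. For $\operatorname{Re}z=\beta>0$ we therefore have the bounds
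\[
\|r^{-1}(\LL_0+z^2)^{-1}r^{-1}\|_{L^2\to L^2}\le C,\qquad \|r^{-1}(\LL_0+z^2)^{-1}\|_{L^2\to L^2}\le\beta^{-1}.
\]
The first is the uniform resolvent estimate of Kato and Yajima \cite{KY}. The second follows from $\|f/r\|_{L^2}\le\|\LL_0^{1/2}f\|_{L^2}$ and the spectral theorem. Take the Laplace transform in time, and apply the first bound to the part of the source in $r<\delta$ and the second to the rest. Plancherel's theorem gives
\[
\|e^{-\beta t}h/r\|_{L^2_tL^2}\le 2k^2\big(Ca_1^2+(\beta\delta)^{-1}\big)\|e^{-\beta t}h/r\|_{L^2_tL^2}.
\]
For $a_1$ small and $\beta$ large this forces $h=0$.
\end{proof}

The next lemma moves a perturbation from a later time to the initial time, without disturbing a given past light cone.

\begin{lem}\label{l:pull}
Let $\bs u$ be a solution on $[0,t_0]$, let $\rho>0$ and let $T>t_0+\rho$. There is $C$ with the following property. If $\ti{\bs u}$ is a solution on $[t_0,T+1]$ in the same sector, with $\ti{\bs u}(t_0)=\bs u(t_0)$ on $(0,\rho)$, then there are data $\widehat{\bs u}_0$ such that
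\[
\widehat{\bs u}_0=\bs u_0\text{ on }(0,t_0+\rho),\qquad\|\widehat{\bs u}_0-\bs u_0\|_\HH\le C\|\ti{\bs u}(t_0)-\bs u(t_0)\|_\HH,\qquad T_+(\widehat{\bs u}_0)>T .
\]
\end{lem}

\begin{proof}
Let $\eps=\|\ti{\bs u}(t_0)-\bs u(t_0)\|_\HH$. Use the coordinates $\s=t+r$, $\tau=t-r$, and put $\s_0=t_0+\rho$, $\tau_0=t_0-\rho$, $\s_1=T+1$. The quadrant $\{\s\ge\s_0,\ \tau\le\tau_0\}$ is the domain of determinacy of $\{t=t_0,\ r\ge\rho\}$ and lies in $\{r\ge\rho\}$. Hence $u$ extends to it as a solution. There, $u+r^{-1/2}\varphi$ solves \eqref{eq:wm} if and only if $\p_\s\p_\tau\varphi=F(\s,\tau,\varphi)$, where $F$ is uniformly Lipschitz in $\varphi$ and $F(\s,\tau,0)=0$.

Let $\varphi_1(\s)$ be the trace of $r^{1/2}(\ti u-u)$ on $\{\tau=\tau_0,\ \s_0\le\s\le\s_1\}$. Then $\varphi_1(\s_0)=0$, and the energy estimate gives $\|\varphi_1'\|_{L^2(\mathrm d\s)}\lesssim\eps$. On the rectangle $\mathcal R=[\s_0,\s_1]\times[-\s_1,\tau_0]$, Picard iteration solves
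\[
\varphi(\s,\tau)=\varphi_1(\s)-\int_{\s_0}^\s\int_\tau^{\tau_0}F(\s',\tau',\varphi)\ud\tau'\ud\s',
\]
and the solution satisfies $|\varphi|+|\p_\tau\varphi|+|\p_\s\varphi-\varphi_1'|\lesssim\eps$.

Define $\widehat u$ on $\{t\ge0,\ \s\le\s_1\}$ as $u+r^{-1/2}\varphi$ in $\mathcal R$. Outside $\mathcal R$, let it be $u$ for $t\le t_0$ and $\ti u$ for $t\ge t_0$. It is continuous across the two characteristic sides of $\mathcal R$ involved, so it is a solution. Its Cauchy data at $t=0$ equal $\bs u_0$ on $(0,\s_0)$ and differ from $\bs u_0$ by $O(\eps)$ in the energy norm on $(\s_0,\s_1)$. Extend them to data $\widehat{\bs u}_0$ with the same bound. By uniqueness and finite speed of propagation, the corresponding solution equals $\widehat u$ for $\s<\s_1$. Near the axis it coincides with $u$ or $\ti u$, so it does not blow up before time $\s_1$.
\end{proof}

\subsection{The Bogomol'nyi variables}
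Given $\bs u$, set
\[
v=\p_ru-\frac{k\sin u}r,\qquad w=\p_tu,\qquad \bfd(\bs u;\rho)=\|(v,w)\|_{L^2(0,\rho)} .
\]
The energy contained in $(0,\rho)$ is
\begin{equation}\label{eq:bog}
\pi\,\bfd(\bs u;\rho)^2+2\pi k\big(\cos u(0)-\cos u(\rho)\big).
\end{equation}
In particular $\bfd(\bs u;\infty)$ is conserved. Also $\bfd(\bs u;\infty)^2\le\E(\bs u)$. A direct computation shows that solutions of \eqref{eq:wm} satisfy
\begin{equation}\label{eq:vw}
\p_tv=-Aw,\quad\p_tw=A^*v,\qquad A=-\p_r+\frac{k\cos u}r,\quad A^*=\p_r+\frac{1+k\cos u}r .
\end{equation}
The incoming and outgoing components $\xi=(r/2)^{1/2}(w+v)$ and $\eta=(r/2)^{1/2}(w-v)$ obey
\begin{equation}\label{eq:transport}
\p_-\xi=-M\eta,\qquad\p_+\eta=M\xi,\qquad M=\frac{k\cos u+1/2}{r}.
\end{equation}
Hence $\p_t(\xi^2+\eta^2)=\p_r(\xi^2-\eta^2)$. For $t_1<t_2<\s$ this gives
\begin{equation}\label{eq:flux}
\bfd(\bs u(t_1);\s-t_1)^2=\bfd(\bs u(t_2);\s-t_2)^2+2\int_{t_1}^{t_2}\eta(t,\s-t)^2\ud t .
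\end{equation}
Similarly, $\int\xi^2\ud t\le\E(\bs u)$ along every outgoing ray. These identities, and the $L^2$ estimates we derive from them, pass from smooth to finite energy solutions by approximation.

Differentiating \eqref{eq:vw} once more, we find that $V=r^{1/2}v$ solves
\begin{equation}\label{eq:V}
\p_+\p_-V+\frac{P}{r^2}V=F,\qquad P=k^2+\frac34+2k\cos u,\qquad F=\frac{k\sin u\,(w^2-v^2)}{r^{1/2}}=\frac{2k\sin u\;\xi\eta}{r^{3/2}} .
\end{equation}
Note that $P\ge(k-1)^2-\frac14>0$.

\subsection{The scale and the momentum of a bubble}
We will repeatedly solve the equation
\begin{equation}\label{eq:ode}
rh'=kch+f,\qquad\text{where }|c-\cos Q_\lam|\le\tfrac14 .
\end{equation}
Its propagator is $\Gamma(r,s)=\exp(k\int_s^rc\ud r'/r')$, which equals $\sin Q_\lam(r)/\sin Q_\lam(s)$ when $c=\cos Q_\lam$. Since $3k/4\ge2$, we have $\Gamma(r,s)\lesssim\min(r/s,s/r)^2$ whenever $s$ lies between $\lam$ and $r$. Let $J$ be the interval with endpoints $\lam$ and $r$. If $f=f_1+f_2$, then Duhamel's formula gives
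\begin{equation}\label{eq:ode-est}
|h(r)-\Gamma(r,\lam)h(\lam)|\lesssim\|f_1/r\|_{L^2(J)}+\|f_2\|_{L^\infty(J)} .
\end{equation}

Fix a smooth nonincreasing function $\Theta$ that is constant on $(-\infty,\pi/3]$, vanishes on $[2\pi/3,\infty)$, and satisfies $\int_0^\infty\Theta(Q)\ud r=1$. Let $\psi=k^{-1}\|\sin Q\|_{L^2}^{-2}\sin Q$. Then
\begin{equation}\label{eq:psi}
|\psi|+|\Lambda_0\psi|\lesssim\min(r^k,r^{-k}),\qquad\|\psi_\ula\|_{L^2(\rho,\infty)}+\|(\Lambda_0\psi)_\ula\|_{L^2(\rho,\infty)}\lesssim(\lam/\rho)^{k-1}.
\end{equation}

\begin{defn}
We say that $\bs u$ \emph{has a bubble in} $(0,\rho)$ if $\bfd(\bs u;\rho)\le a_1$ and $u(r_1)=\pi/2$ for some $r_1<\rho/4$. The scale and the momentum of this bubble are
\[
\lam=\int_0^\rho\Theta(u)\ud r,\qquad b=\ang{w\mid\psi_\ula}.
\]
\end{defn}

\begin{lem}\label{l:bubble}
If $a_1$ is small enough and $\bs u$ has a bubble in $(0,\rho)$, then $u(0)=0$, $\lam=r_1(1+O(a_1))$, and
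\begin{equation}\label{eq:shape}
|u(r)-Q_\lam(r)|\lesssim\|v\|_{L^2(0,\max(r,2\lam))}\qquad\text{for }0<r<\rho .
\end{equation}
\end{lem}

\begin{proof}
The function $h=u-Q_{r_1}$ vanishes at $r_1$ and solves $rh'=kch+rv$, with $|c-\cos Q_{r_1}|\le|h|$. By \eqref{eq:ode-est} and a continuity argument starting from $r_1$, $|h(r)|$ is bounded by a constant times the $L^2$ norm of $v$ between $r_1$ and $r$. Thus $\Theta(u)-\Theta(Q_{r_1})$ vanishes on $(0,\rho)$ outside $[\frac23r_1,\frac32r_1]$, and $|\lam/r_1-1|\lesssim\|v\|_{L^2(0,3r_1/2)}$. The lemma follows.
\end{proof}

We fix $a_1$ so that both Lemma~\ref{l:unique} and Lemma~\ref{l:bubble} hold, with $|u-Q_\lam|\le\frac1{10}$ in the latter. Then $\lam$ does not depend on the admissible radius $\rho$. A solution that has a bubble with $\lam(t)$ bounded below cannot blow up. Along a solution, \eqref{eq:vw} gives
\begin{equation}\label{eq:mod}
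\lam'=\int_{\lam/2}^{2\lam}\Theta'(u)w\ud r,\qquad
b'=k\ang{v\mid r^{-1}(\cos u-\cos Q_\lam)\psi_\ula}-\frac{\lam'}\lam\ang{w\mid(\Lambda_0\psi)_\ula}.
\end{equation}
In particular $|\lam'|\lesssim\|w\|_{L^2(0,2\lam)}$.

\section{Modulation analysis}

\subsection{The law of inertia}
The following proposition requires regularity only of the data that travel in along the relevant light rays. Far from the bubble, the solution is subject to nothing beyond an energy bound.

\begin{prop}\label{p:inertia}
Let $a_0>0$ be sufficiently small, depending only on $k$. For every $E\ge1$ there are $R\ge10$, $y_*>0$ and $C_0$ with the following property. Let $\bs u$ be a solution on $[0,t_*]$ with $\E(\bs u)\le E$, and let $0<\ell\le t_*/R$. Assume that
\begin{enumerate}[\upshape(a)]
\item $\bfd(\bs u(t_*-R\ell);(R+3)\ell)\le a_0$;
\item the data are smooth near the initial points of the rays $t+r=\s$ with $\s\in[t_*-\ell,t_*+3\ell]$, and $\ell^{1/2}|\xi|+\ell^{3/2}|\p_+V|\le a_0$ at these points;
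\item for $t\in[t_*-\ell,t_*]$, $\bs u(t)$ has a bubble in $(0,\ell)$, and
\[
y:=\lam(t_*)/\ell\le y_*,\qquad\tfrac12\le\lam(t)/\lam(t_*)\le2,\qquad|b(t)|\le a_0y .
\]
\end{enumerate}
Then, for $t\in[t_*,t_*+2\ell]$, the solution exists, has a bubble in $(0,\ell)$, and satisfies
\begin{equation}\label{eq:inertia}
|b(t)-b(t_*)|+\ell^{-1}\big|\lam(t)-\lam(t_*)+(t-t_*)b(t_*)\big|\le C_0y^{5/4}.
\end{equation}
\end{prop}

\begin{proof}
By scaling we take $\ell=1$. By (a) and \eqref{eq:flux}, $\bfd(\bs u(t);1)\le a_0$ for $t_*-1\le t\le t_*+2$, while the solution exists. It suffices to prove \eqref{eq:inertia} on $[t_*,t_1]$, where $t_1\le t_*+2$, under the assumption that the solution exists and has a bubble with
\[
y/4\le\lam\le4y,\qquad|b|\le2a_0y\qquad\text{on }[t_*-1,t_1].
\]
Indeed, for small $y$ the estimate \eqref{eq:inertia} improves these bounds, and they exclude blow-up. We may also assume that $\bs u$ is smooth. To see this, approximate the data by smooth data that agree with them near the points in (b), which changes the constants in the hypotheses arbitrarily little.

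For $t_*-1<t\le t_1$ define $\rho=(t-t_*+1)/100$ and
\begin{gather*}
\om=\tfrac12(r/\rho)^{1/2},\qquad e=(1+\om)(\p_+V)^2+(1-\om)(\p_-V)^2+2r^{-2}PV^2,\\
\II=\int_0^\rho e\ud r,\qquad\NN=\rho\,\II^{1/2},\qquad S=\|v\|_{L^\infty(0,\rho)}+\|w\|_{L^\infty(0,\rho)} .
\end{gather*}
On $(0,\rho)$ we have $e\simeq(\p_tV)^2+(\p_rV)^2+r^{-2}V^2$. In Steps 1--3 the implicit constants depend only on $k$.

\emph{Step 1: the incoming flux.} We claim that
\begin{equation}\label{eq:in}
|\p_+V(t,\rho)|\lesssim a_0\rho^{-3/2}.
\end{equation}
Take $R=10+E/a_0^2$, and consider the incoming ray from the initial time to $(t,\rho)$. By \eqref{eq:flux}, $\int\eta^2\ud r\le a_0^2$ on the part of the ray where $r\le R-1$, and $\int\eta^2\ud r\le E$ on the rest. Hence $\int|\eta|r^{-p}\ud r\lesssim a_0\rho^{1/2-p}$ along the ray, for $p\ge1$. By \eqref{eq:transport} and (b), $|\xi|\lesssim a_0\rho^{-1/2}$ on the ray. By \eqref{eq:V},
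\[
|\p_-(\p_+V)|\lesssim r^{-2}(|\xi|+|\eta|)+r^{-3/2}|\xi||\eta| .
\]
Integrating along the ray and using (b) gives \eqref{eq:in}.

\emph{Step 2: a pointwise bound.} We claim that
\begin{equation}\label{eq:S}
\rho S\lesssim\NN+a_0 .
\end{equation}
For $v$ this follows from
\begin{equation}\label{eq:v-point}
v(r)^2=V(r)^2/r\lesssim\int_0^re\ud r' .
\end{equation}
The function $w$ solves $r\p_rw=k\cos u\,w+r\p_tv$. This has the form \eqref{eq:ode}, and $\|\p_tv\|_{L^2(0,\rho)}\lesssim\II^{1/2}$.

Suppose first that $\rho\le\lam$. Choose $s\in[\rho/2,\rho]$ with $|w(s)|\lesssim a_0/\rho$. Duhamel's formula from $s$ gives $|w|\lesssim a_0/\rho+\II^{1/2}$ on $(0,\rho)$.

Suppose now that $\rho>\lam$. By \eqref{eq:ode-est}, $w=w(\lam)\Gamma(\cdot,\lam)+O(\II^{1/2})$ on $(0,\rho)$. The function $\Gamma(\cdot,\lam)$ is positive and bounded, and it is bounded below on $[\lam/2,\lam]$. Pairing with $\psi_\ula$ and using \eqref{eq:psi}, we obtain
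\[
\lam|w(\lam)|\lesssim|b|+\lam\II^{1/2}+a_0\lam/\rho+E^{1/2}\lam^2 .
\]
Since $|b|\lesssim a_0\lam$, this proves \eqref{eq:S} if $y_*\le a_0E^{-1/2}$.

\emph{Step 3: the energy--Morawetz estimate.} Multiplying \eqref{eq:V} by $2(1+\om)\p_+V+2(1-\om)\p_-V$ gives
\begin{align*}
\p_te&-\p_r\Big((1+\om)(\p_+V)^2-(1-\om)(\p_-V)^2-2\om\frac{PV^2}{r^2}\Big)\\
&=(\p_t\om-\p_r\om)(\p_+V)^2-(\p_t\om+\p_r\om)(\p_-V)^2+\Big(2\p_tP+2\om\p_rP-\frac{3\om P}r\Big)\frac{V^2}{r^2}\\
&\quad+2F\big((1+\om)\p_+V+(1-\om)\p_-V\big).
\end{align*}
For $r\le\rho$ we have $|\p_t\om|\le\p_r\om/100$ and $\p_r\om=\om/2r$. Moreover,
\[
\p_tP=-2kw\sin u\le2kS,\qquad\p_rP=-2kv\sin u-2k^2r^{-1}\sin^2u\le2kS .
\]
By \eqref{eq:bog}, $\int_0^\rho F^2\ud r\lesssim S^4\int_0^\rho r^{-1}\sin^2u\ud r\lesssim S^4$. The boundary terms vanish at $r=0$. At $r=\rho$ we have $\om=\frac12$, and the boundary terms, including $\rho'e$, add up to at most $2(\p_+V)^2$. Using \eqref{eq:in}, we arrive at
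\[
\II'+\frac14\int_0^\rho\frac\om re\ud r\le C\big(a_0^2\rho^{-3}+S\II+S^2\II^{1/2}\big).
\]
Now $\rho^2\int_0^\rho\om r^{-1}e\ud r\ge\NN^2/2\rho$ and $\rho'=1/100$. With \eqref{eq:S} we deduce
\begin{equation}\label{eq:N}
(\NN^2)'+\frac{\rho^2}5\int_0^\rho\frac\om re\ud r\le\frac C\rho\big(a_0^2+\NN^3\big),
\end{equation}
where the second term on the left is at least $\NN^2/10\rho$. By smoothness, $\NN\to0$ as $t\downarrow t_*-1$. If $a_0$ is small, \eqref{eq:N} therefore keeps $\NN\lesssim a_0$ up to time $t_1$.

On $[t_*,t_1]$ we have $\rho\simeq1$. From \eqref{eq:S}, and by integrating \eqref{eq:N}, we conclude that
\begin{equation}\label{eq:B}
S\lesssim1,\qquad\int_{t_*}^{t_1}B^2\ud t\lesssim1,\qquad\text{where }B^2:=1+\int_0^\rho r^{-1/2}e\ud r .
\end{equation}

\emph{Step 4: the modulation equations.} Let $t\in[t_*,t_1]$, and allow constants to depend on $E$. For $r<\rho$, \eqref{eq:v-point} and \eqref{eq:shape} give
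\[
|v|\lesssim r^{1/4}B,\qquad|u-Q_\lam|\lesssim r+\lam .
\]
The function $z=w-w(\lam)\sin Q_\lam$ vanishes at $\lam$ and solves
\[
r\p_rz=k\cos Q_\lam\,z+r\p_tv+k(\cos u-\cos Q_\lam)w .
\]
By \eqref{eq:ode-est}, $|z|\lesssim(r+\lam)^{1/4}B$ on $(0,\rho)$. We insert these bounds into \eqref{eq:mod} and into the definition of $b$. The integrals converge by \eqref{eq:psi}, because $k\ge3$, and the region $r>\rho$ contributes $O(\lam^2)$. Using
\[
\ang{\sin Q_\lam\mid\psi_\ula}=\frac\lam k,\qquad\int_0^\infty\Theta'(Q_\lam)\sin Q_\lam\ud r=-\frac\lam k,\qquad\ang{\sin Q\mid\Lambda_0\psi}=0,
\]
we obtain $|\lam'|\lesssim\lam$ and
\[
b=\frac\lam kw(\lam)+O(\lam^{5/4}B),\qquad\lam'=-\frac\lam kw(\lam)+O(\lam^{5/4}B),\qquad|b'|\lesssim\lam^{5/4}B .
\]
By \eqref{eq:B}, $\int_{t_*}^{t_1}(|b'|+|\lam'+b|)\ud t\lesssim y^{5/4}$. This implies \eqref{eq:inertia}.
\end{proof}

We now fix $a_0$. We take it so small that, in addition, \eqref{eq:shape} yields $|u-Q_\lam|\le a_1$ on $(0,\rho)$ whenever $\bfd(\bs u;\rho)\le a_0$.

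\subsection{A small wave with nonzero impulse}

\begin{lem}\label{l:pulse}
There are smooth data $\bs U_0\in\HH_{0,0}$, supported in $\{r\le1\}$, and a constant $\gamma>0$ with the following property. For small $\al\in\R$, the solution $U$ of \eqref{eq:wm} with data $\al\bs U_0$ is global, and $Y=r^{-k}U$ satisfies
\begin{equation}\label{eq:decay}
|Y|+\ang{t+r}|\p_+Y|+\ang{t-r}|\p_-Y|\lesssim|\al|\big(\ang{t+r}\ang{t-r}\big)^{-k-1/2}.
\end{equation}
Moreover, the function $q(t)=Y(t,0)$ satisfies
\begin{equation}\label{eq:impulse}
\int_\R q(t)\ud t=\gamma\al^3+O(|\al|^5).
\end{equation}
\end{lem}

\begin{proof}
Let $\bs U_0$ be any smooth compactly supported data for now. As a radial function on $\R^{1+(2k+2)}$, $Y$ solves
\begin{equation}\label{eq:Y}
\p_t^2Y-\Delta Y=r^{-k-2}g(U),\qquad g(U)=k^2\big(U-\tfrac12\sin2U\big)=U^3Z(U^2),
\end{equation}
where $Z$ is entire and $Z(0)=2k^2/3$. We use the conformal method \cite{Chr86}. Put
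\[
\vartheta\pm\chi=2\arctan(t\pm r),\qquad\Omega=\cos\vartheta+\cos\chi=\frac2{\ang{t+r}\ang{t-r}},\qquad Y=\Omega^{k+1/2}\Phi .
\]
Since $r\Omega=\sin\chi$, equation \eqref{eq:Y} becomes
\[
\big(\p_\vartheta^2-\Delta_{\Sp^{2k+2}}+(k+\tfrac12)^2\big)\Phi=\Omega\,(\sin\chi)^{2k-2}\,\Phi^3Z\big(\Omega(\sin\chi)^{2k}\Phi^2\big).
\]
This is a semilinear wave equation with smooth coefficients and smooth data on $\R\times\Sp^{2k+2}$. For small $\al$ it has a smooth solution for $|\vartheta|\le\pi$, and $\Phi=\al\Phi_{\rm lin}+O(|\al|^3)$ in $C^1$. This proves \eqref{eq:decay}. It also shows that
\[
U=\al U_{\rm lin}+O(|\al|^3r^k\Omega^{k+1/2}),
\]
where $U_{\rm lin}$ solves $(\p_t^2+\LL_0)U_{\rm lin}=0$ with data $\bs U_0$.

Integrating \eqref{eq:Y} against $r\ud r$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\p_tY\,r\ud r=-2kq(t)+\int_0^\infty g(U)r^{-k-1}\ud r .
\]
By \eqref{eq:decay}, the integral on the left tends to zero as $|t|\to\infty$. Hence
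\[
\int_\R q\ud t=\frac k3\al^3\,\mathcal T(U_{\rm lin},U_{\rm lin},U_{\rm lin})+O(|\al|^5),\qquad\mathcal T(U_1,U_2,U_3):=\iint U_1U_2U_3\,r^{-k-1}\ud r\ud t .
\]

It remains to find a free wave, with smooth compactly supported data, on which this cubic form is nonzero. Rescaling and a change of sign then give the required support and the sign of $\gamma$. By polarization it suffices to show that $\mathcal T\not\equiv0$ on such waves. Take $U_1\ne0$, and take $U_2$ with $U_2(0,r)=r^k$ near $r=0$. The free waves $U_2^\rho(t,r)=\rho^kU_2(t/\rho,r/\rho)$ are bounded by $Cr^k$ and converge pointwise to $r^k$ as $\rho\to\infty$. By dominated convergence,
\[
\mathcal T(U_1,U_1,U_2^\rho)\to\iint U_1^2\,r^{-1}\ud r\ud t\in(0,\infty).\qedhere
\]
\end{proof}

Outside a bubble the solution is close to $\pi$. We therefore use the Bogomol'nyi variables of $\pi+U$, namely $v_U=\p_rU+kr^{-1}\sin U$ and $w_U=\p_tU$, together with the corresponding $\xi_U,\eta_U$. Let $\WW=|\p_tU|+|\p_rU|+|U|/r$. By \eqref{eq:decay},
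\begin{equation}\label{eq:W}
\ang t^{1/2}\|U\|_{L^\infty}+\|\WW\|_{L^2\cap L^\infty}\lesssim|\al|,\qquad\WW\lesssim r^{k-1}\ang t^{-2k-1}\quad\text{for }r\le\ang t/2,
\end{equation}
and, for all $t$ and $r$,
\begin{equation}\label{eq:vU}
|v_U-2kq(t)r^{k-1}|\lesssim r^k\ang t^{-2}.
\end{equation}

\subsection{The effect of the pulse on the innermost bubble}\label{s:kick}
Let $\bs u$ be a solution with $N\ge1$ in Theorem~\ref{t:sr}. Using the symmetries, assume that $m=0$ and $\iota_1=1$. Put $E=\E(\bs u)+1$. From here on, implicit constants may depend on $E$. Given a small $\mu>0$, define
\[
D=\mu^{2-k+1/10},\qquad D_1=\mu^{-k},\qquad L=\mu^{-4k}.
\]
Fix times $t_j\uparrow T_+$, and set
\[
\nu_j=\lam_1(t_j)/\mu,\qquad s_j=t_j+2L\nu_j,\qquad\Sigma_j=[s_j-D\nu_j,\ s_j+D_1\nu_j].
\]
By Theorem~\ref{t:sr}, $\Sigma_j\subset(t_j,T_+)$ for large $j$, and $|\Sigma_j|/s_j\to0$. Let $\bs u_0^j$ be any data such that
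\begin{equation}\label{eq:base}
\bs u_0^j=\bs u_0\ \text{ to the left of }\Sigma_j,\qquad\|\bs u_0^j-\bs u_0\|_\HH\to0 .
\end{equation}
With $U$ as in Lemma~\ref{l:pulse}, let $G^\al(\s)=\xi_U(-L,L+\s)$ for $\s>-D$, and $G^\al(\s)=0$ otherwise. This function is supported in $[-D,1]$. We add a pulse to the velocity:
\[
\bs u_0^{j,\al}=\bs u_0^j+\Big(0,\ \Big(\frac2{r\nu_j}\Big)^{1/2}G^\al\Big(\frac{r-s_j}{\nu_j}\Big)\Big).
\]
The pulse depends continuously on $\al$, and its norm in $\HH$ is $O(|\al|)$, uniformly in $\mu$ and $j$. Let $\bs u^{j,\al}$ be the resulting solution. We call $((t-s_j)/\nu_j,\ r/\nu_j)$ the \emph{pulse coordinates}.

\begin{prop}\label{p:kick}
Let $a>0$ be small, then $\mu$ small, and then $j$ large. For all $|\al|\le a$, the solution $\bs u^{j,\al}$, written in pulse coordinates, exists up to time $D$ and has the following properties:
\begin{enumerate}[\upshape(i)]
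\item $\bfd(\bs u^{j,\al}(-L);L+D_1)\lesssim a$;
\item for $|t|\le D$ it has a bubble in $(0,D)$, with $|\lam(t)-\mu|\lesssim\mu^{11/10}$ and $|b(t)|\lesssim\mu^{k-1}$;
\item $b(D)=\mu^{k-1}\big(c_k\gamma\al^3+O(|\al|^5)+O(\mu^{1/10})\big)$, where $c_k=4\|\sin Q\|_{L^2}^{-2}$.
\end{enumerate}
The implicit constants are independent of $a,\mu,j,\al$.
\end{prop}

\begin{proof}
We work in pulse coordinates and drop the superscripts. The symbol $o(1)$ refers to $j\to\infty$ with $\mu$ fixed, uniformly in $\al$. Set
\[
\ti v=v-v_U,\qquad\ti w=w-w_U,\qquad X(t)=\|(\ti v,\ti w)(t)\|_{L^2(0,D_1-t)} .
\]

\emph{Step 1: arrival of the pulse.} By \eqref{eq:causal}, the solution exists for $t<-D$. In the cone $t+r<-D$ it coincides with the unperturbed solution, which at time $-2L$ converges to $(Q_\mu,0)$ on bounded intervals. By \eqref{eq:flux}, $\bfd(\bs u(t);-D-t)=o(1)$ for $-2L\le t<-D$, and the flux of $\eta$ through $\{t+r=-D,\ t\ge-2L\}$ is $o(1)$. By \eqref{eq:mod},
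\begin{equation}\label{eq:early}
\lam(t)=\mu+o(1)\qquad\text{for }-2L\le t\le-2D .
\end{equation}

Consider the points $(-L,r)$ with $r\in J=[L-D,L+D_1]$. The incoming rays through them start in $\Sigma_j$, where the energy of $\bs u_0^j$ is $o(1)$. Integrating the first equation in \eqref{eq:transport} along these rays gives
\[
\|\xi(-L,r)-G^\al(r-L)\|_{L^2(J;\mathrm dr)}\lesssim(D_1/L)^{1/2}+o(1).
\]
The outgoing rays through these points cross $t+r=-D$ at most $D_1$ units of time earlier. The second equation in \eqref{eq:transport} therefore gives
\[
\|\eta(-L)\|_{L^2(J;\mathrm dr)}\lesssim D_1/L+o(1).
\]
On the other hand, \eqref{eq:decay} implies
\[
\|\eta_U(-L)\|_{L^2(\mathrm dr)}\lesssim L^{-1},\qquad\|\xi_U(-L)\|_{L^2((0,L-D);\mathrm dr)}\lesssim D^{-k-1}\le\mu^k .
\]
Altogether $X(-L)\lesssim\mu^k$ for large $j$, which proves (i). By \eqref{eq:flux}, $\bfd(\bs u(t);D_1-t)\lesssim a$ at later times.

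\emph{Step 2: the relative energy.} We argue by continuity on $[-L,D]$, assuming that the solution has a bubble with $\mu/2\le\lam\le2\mu$, and that $X\le\mu$. Subtracting the equations \eqref{eq:vw} for $u$ and for $\pi+U$, we get
\begin{equation}\label{eq:rel}
\p_t\ti v=-A\ti w-\frac{kK}rw_U,\qquad\p_t\ti w=A^*\ti v+\frac{kK}rv_U,\qquad K=\cos u+\cos U .
\end{equation}
As in \eqref{eq:flux}, it follows that $X'\lesssim\|K\WW/r\|_{L^2(0,D_1-t)}$.

Let $\zeta=\min(1,(\mu/r)^k)$. Splitting the integrals at $r=\ang t/2$ and using \eqref{eq:W}, we find
\begin{equation}\label{eq:zeta}
\begin{gathered}
\|\zeta\WW/r\|_{L^2}\lesssim\mu^{k-1}\ang t^{-k-1},\qquad\|\zeta\WW\|_{L^2}\lesssim\mu^{k-1}\ang t^{-k},\\
\|\WW/r\|_{L^2}\lesssim\ang t^{-1},\qquad\int_0^\infty\zeta\WW\ud r\lesssim\mu^{k-1}.
\end{gathered}
\end{equation}
On $(0,D_1-t)$ the function $h=u-Q_\lam-U$ solves \eqref{eq:ode}, with $c=\int_0^1\cos(Q_\lam+U+sh)\ud s$ and
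\[
f=r\ti v+k\big(\sin(Q_\lam+U)-\sin Q_\lam+\sin U\big)=r\ti v+O(\zeta|U|).
\]
By \eqref{eq:shape} and \eqref{eq:W}, $|h(\lam)|\lesssim X+\mu^k\ang t^{-k}$. Hence \eqref{eq:ode-est} gives
\begin{equation}\label{eq:h}
\|h\|_{L^\infty(0,D_1-t)}\lesssim X+\mu^{k-1}\ang t^{-k}.
\end{equation}
We also have
\begin{equation}\label{eq:K}
K=1+\cos Q_\lam+O\big(\zeta|U|+|h||U|+h^2\big),\qquad0\le1+\cos Q_\lam\lesssim\zeta^2 .
\end{equation}
Combining \eqref{eq:W} and \eqref{eq:zeta}--\eqref{eq:K}, we obtain
\[
X'\lesssim\mu^{k-1}\ang t^{-k-1}+\big(\ang t^{-3/2}+\mu\ang t^{-1}\big)X .
\]
Since $\mu\log L\lesssim1$, Gronwall's inequality yields
\begin{equation}\label{eq:X}
X(t)\lesssim\mu^k+\mu^{k-1}\int_{-\infty}^t\ang s^{-k-1}\ud s .
\end{equation}
Thus $X+\|h\|_{L^\infty}+|\lam'|\lesssim\mu^{k-1}$. With \eqref{eq:early} we get $|\lam-\mu|\lesssim D\mu^{k-1}=\mu^{11/10}$. This closes the continuity argument, and the solution exists up to time $D$.

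\emph{Step 3: the momentum.} Let $\ti b=\ang{\ti w\mid\psi_\ula}$. By \eqref{eq:W} and \eqref{eq:psi},
\begin{equation}\label{eq:b-tib}
|b-\ti b|\lesssim(\mu/\ang t)^{k-1}.
\end{equation}
The region $r>D_1/2$ contributes $O(\mu^{2k})$ to $\ti b$ and to each pairing below. So \eqref{eq:X} gives $|\ti b|\lesssim\mu^{k-1}$, which completes the proof of (ii). It also gives $|\ti b(-2D)|\lesssim\mu^k$. By \eqref{eq:rel},
\[
\ti b'=k\ang{\ti v\mid r^{-1}(\cos u-\cos Q_\lam)\psi_\ula}-\frac{\lam'}\lam\ang{\ti w\mid(\Lambda_0\psi)_\ula}+k\int_0^\infty Kv_U\psi_\ula\ud r .
\]
We have $|\cos u-\cos Q_\lam|\le|h|+|U|$ and $\psi_\ula\lesssim\zeta/\mu$. By Step 2 and \eqref{eq:zeta}, the first two terms are $O(\mu^{2k-3})$. In the third, replacing $K$ by $1+\cos Q_\lam$ costs $O(\mu^{2k-3})$, by \eqref{eq:K} and the last bound in \eqref{eq:zeta}. Replacing $v_U$ by $2kqr^{k-1}$ then costs $O(\mu^k\ang t^{-2})$, by \eqref{eq:vU}. Finally,
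\[
\int_0^\infty(1+\cos Q)\sin Q\,r^{k-1}\ud r=\int_0^\infty\frac{4r^{2k-1}}{(1+r^{2k})^2}\ud r=\frac2k .
\]
We arrive at a precise form of \eqref{eq:formal}:
\[
\ti b'=c_kq(t)\lam^{k-1}+O\big(\mu^{2k-3}+\mu^k\ang t^{-2}\big).
\]
Integrate over $[-2D,D]$, and note that $D\mu^{2k-3}=\mu^{k-1+1/10}$. Then (iii) follows from \eqref{eq:decay}, \eqref{eq:impulse} and \eqref{eq:b-tib}.
\end{proof}

\section{The proof of generic global regularity}
We first derive two consequences of Propositions~\ref{p:inertia} and~\ref{p:kick}. The first creates a singularity with one bubble, and the second removes such a singularity. In both proofs we use the normalization and the notation of Section~\ref{s:kick}. We choose $a$, then $\mu$, and then $j$. Since $\|\bs u_0^{j,\al}-\bs u_0\|_\HH\lesssim a+o(1)$, the perturbation is as small as we wish. It vanishes on $(0,t_j)$.

\subsection{Forcing a collapse}

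\begin{prop}\label{p:collapse}
Suppose that $\bs u$ does not scatter in forward time, and let $s<T_+(\bs u_0)$. Then there are data arbitrarily close to $\bs u_0$, and equal to $\bs u_0$ on $(0,s)$, whose solution blows up with exactly one bubble at a finite time greater than $s$.
\end{prop}

\begin{proof}
Define $\bs u_0^j$ by changing $\bs u_0$ only on $\Sigma_j$. There we replace $u_0$ by the affine function with the same endpoint values, and $\dot u_0$ by zero. The energy of $\bs u_0$ in $\Sigma_j$ tends to zero, so \eqref{eq:base} holds. Take $\al=a$.

We use pulse coordinates. In them $\Sigma_j$ has fixed length and moves off to $r=\infty$, and the slope of the affine function is $o(r^{-1/2})$. Hence the initial values of $\xi$ and $\p_+V$ tend to zero uniformly on the rays $1<t+r<D_1$. By Proposition~\ref{p:kick}(i) and \eqref{eq:flux}, hypotheses (a) and (b) of Proposition~\ref{p:inertia} therefore hold whenever
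\begin{equation}\label{eq:window}
[t_*-\ell,t_*+3\ell]\subset(1,D_1).
\end{equation}

Let $\kappa=a_0/100$ and $\tau_0=D$. Define recursively
\[
p_i=\frac{\lam(\tau_i)}{b(\tau_i)},\qquad\ell_i=\kappa\min(\tau_i,p_i),\qquad\tau_{i+1}=\tau_i+2\ell_i,\qquad y_i=\frac{\lam(\tau_i)}{\ell_i},\qquad\theta_i=\frac{2\ell_i}{p_i}.
\]
By Proposition~\ref{p:kick}, $p_0\simeq a^{-3}\mu^{2-k}$ and $\theta_0\simeq a^3\mu^{1/10}$. We show by induction that Proposition~\ref{p:inertia} applies with $(t_*,\ell)=(\tau_i,\ell_i)$, and that
\begin{equation}\label{eq:induct}
\lam(\tau_{i+1})\le\lam(\tau_i),\qquad0<p_{i+1}\le p_i-\ell_i .
\end{equation}

Assume this for all indices less than $i$. Then $\tau_i+3\ell_i\le D+2p_0<D_1$, so \eqref{eq:window} holds. Also $\theta_i\ge\theta_0$. If $\tau_i\le p_i$, then $y_i\lesssim\mu/D\le\mu^{19/10}$. If $\tau_i>p_i$, then $\theta_i=2\kappa$ and $y_i=b(\tau_i)/\kappa\lesssim a$, because $|b|\lesssim\bfd(\bs u;1)+\lam^{k-1}$. In both cases
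\begin{equation}\label{eq:small}
y_i^{1/4}\le\eps_0\theta_i^2,
\end{equation}
where $\eps_0$ is as small as we wish, independently of $i$, once $a$ and then $\mu$ are small.

For $i=0$, hypothesis (c) follows from Proposition~\ref{p:kick}(ii), since $\mu^{k-1}\ll y_0$. For $i\ge1$ it follows from \eqref{eq:step} below, taken at the previous index, since $\ell_i\le2\ell_{i-1}$ and $b(\tau_i)\le\kappa y_i$. So Proposition~\ref{p:inertia} applies. With \eqref{eq:small} it gives, for $t\in[\tau_i,\tau_{i+1}]$,
\begin{equation}\label{eq:step}
\frac{b(t)}{b(\tau_i)}=1+O(\eps_0\theta_i),\qquad\frac{\lam(t)}{\lam(\tau_i)}=1-\frac{t-\tau_i}{p_i}+O(\eps_0\theta_i).
\end{equation}
Thus $\lam(\tau_{i+1})\le\lam(\tau_i)$ and $0<p_{i+1}\le(1-\theta_i/2)p_i$. This is \eqref{eq:induct}.

By \eqref{eq:induct}, $\sum\ell_i\le p_0$. So $\tau_i$ increases to a limit $\tau_\infty\le D+2p_0$, and $\lam(\tau_i)=y_i\ell_i\to0$. The solution therefore blows up at time $\tau_\infty$. By \eqref{eq:bog}, its energy in $\{r\le1\}$ stays below $\E(\bs Q)+O(a^2)$ for $D\le t<\tau_\infty$. Hence $N=1$. In the original coordinates, the blow-up time exceeds $s_j>s$.
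\end{proof}

\subsection{Holding a bubble}

\begin{prop}\label{p:hold}
Suppose that $\bs u$ blows up at time $T$ with exactly one bubble, and that its radiation $\bs u^*$ exists on $[T,T_1+1]$ for some $T_1>T$. Suppose also that $\bs u_0$ coincides on $[T,\infty)$ with a pair $\bs\varphi$ of functions in $C^\infty(0,\infty)$. Then, for every $s<T$, there are data arbitrarily close to $\bs u_0$, and equal to $\bs u_0$ on $(0,s)$, with $T_+>T_1$.
\end{prop}

\begin{proof}
To the right of $\min\Sigma_j$, set $\bs u_0^j=\bs\varphi+(\beta_j\chi,0)$. Here $\chi\in C_c^\infty(0,\infty)$ equals $1$ near $T$, and the constant $\beta_j$ makes $u_0^j$ continuous. Since $\min\Sigma_j\to T$, we have $\beta_j\to0$, and \eqref{eq:base} holds.

With our normalization, $u^*(t,0)=\pi$. The identity $\E(\bs u)=\E(\bs Q)+\E(\bs u^*)$ and \eqref{eq:bog} show that
\begin{equation}\label{eq:same}
\bfd(\bs u;\infty)=\bfd(\bs u^*;\infty).
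\end{equation}
By compactness there is $\delta\in(0,1)$ such that, for $T\le t\le T_1+1$,
\begin{equation}\label{eq:delta}
\bfd(\bs u^*(t);\delta)\le a_0/2,\qquad|u^*(t,r)-\pi|\le a_1\quad\text{for }r<\delta .
\end{equation}
We first show that the perturbed solution inherits this smallness for as long as its bubble remains concentrated.

\begin{claim}\label{c:stable}
Let $j$ be large, $|\al|\le a$ and $t'\in[s_j,T_1+1]$. Suppose that $\bs u^{j,\al}$ exists on $[0,t']$, and that for each $t\in[s_j,t']$ the function $u^{j,\al}(t)$ takes the value $\pi/2$ at some $r\le\nu_j^{1/3}$. Then $\bfd(\bs u^{j,\al}(t);\delta)<a_0$ on $[s_j,t']$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c:stable}]
Suppose that the claim fails for a sequence of solutions $\bs u^j=\bs u^{j,\al_j}$. Let $t_j'\ge s_j$ be the first time at which $\bfd(\bs u^j;\delta)\ge a_0$. We may assume that $t_j'\to t_\infty\in[T,T_1+1]$.

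The $u^j$ are uniformly bounded, their first derivatives are bounded in $L^\infty_tL^2$, and $\p_t^2u^j$ is bounded in $L_t^\infty H^{-1}_{\rm loc}(0,\infty)$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly in $\{r>0\}$ to a distributional solution $\ti u$ on $[0,t_\infty]$ with bounded energy. The first derivatives converge weakly in $L^2$, uniformly in time, and their limits are weakly continuous in time.

The pulses tend weakly to zero, so $\ti u$ has data $\bs u_0$. Moreover $\ti u=u$ for $t+r<T$. Lemma~\ref{l:unique} shows that $\ti u=u$ for $t<T$. By weak continuity, $\ti{\bs u}(T)=\bs u^*(T)$.

For $s_j\le t<t_j'$, $\bs u^j(t)$ has a bubble in $(0,\delta)$, with $\bfd<a_0$ and with scale tending to zero. By \eqref{eq:shape}, $|\ti u-\pi|\le a_1$ for $r<\delta$ and $T<t<t_\infty$. A second application of Lemma~\ref{l:unique} gives $\ti u=u^*$ on $[T,t_\infty]$.

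We now use weak lower semicontinuity on $(\delta,\infty)$ and the conservation of $\bfd(\,\cdot\,;\infty)$. With \eqref{eq:same} and \eqref{eq:delta}, they give
\[
\limsup_{j\to\infty}\bfd(\bs u^j(t_j');\delta)^2\le\big(\bfd(\bs u;\infty)+Ca\big)^2-\bfd(\bs u^*;\infty)^2+\bfd(\bs u^*(t_\infty);\delta)^2\le C'a+\frac{a_0^2}4 .
\]
For small $a$ this contradicts the choice of $t_j'$.
\end{proof}

Choose $\kappa\in(0,1/2R)$ with $(R+3)\kappa T_1\le\delta$. The initial values of $\xi$ and $\p_+V$ are bounded on $(s_j+\nu_j,T_1+1]$ by a constant that depends only on $\bs\varphi$, $\chi$, $T$ and $T_1$. After decreasing $\kappa$, hypothesis (b) of Proposition~\ref{p:inertia} therefore holds on these rays for all $\ell\le\kappa T_1$. The constant $\kappa$ is fixed before $\mu$.

We pass to pulse coordinates, and set
\[
\tau_i=(1+2\kappa)^iD,\qquad\ell_i=\kappa\tau_i,\qquad x_i(\al)=\frac{\tau_i\,b(\tau_i)}{\lam(\tau_i)},\qquad\theta=\tfrac12c_k\gamma a^3\mu^{1/10}.
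\]
We construct nested compact intervals $I_i\subset[-a,a]$, continuing until $s_j+\nu_j\tau_i>T_1$, with the following properties.
\begin{itemize}
\item For $\al\in I_i$, the solution exists up to time $\tau_i$ and has a bubble on $[0,\tau_i]$. Its scale satisfies $\lam(\tau_i)\le2\mu(\tau_i/D)^{1/2}$, and $\lam\le4\mu(\tau_i/D)^{1/2}$ on $[0,\tau_i]$.
\item For $\al\in I_i$, hypothesis (c) of Proposition~\ref{p:inertia} holds with $(t_*,\ell)=(\tau_i,\ell_i)$.
\item The continuous function $x_i$ maps $I_i$ onto $[-\theta,\theta]$.
\end{itemize}
By Proposition~\ref{p:kick}, $x_0(-a)<-\theta$ and $x_0(a)>\theta$. So $x_0$ maps some subinterval $I_0$ onto $[-\theta,\theta]$. The other properties follow from Proposition~\ref{p:kick}(ii).

Suppose that $I_i$ has been found and that $s_j+\nu_j\tau_i\le T_1$. Let $\al\in I_i$. In the original coordinates the bubble has had scale $O(\nu_j^{1/2})$ since time $s_j$, so Claim~\ref{c:stable} applies. Since $\tau_i-R\ell_i\ge0$ and $(R+3)\ell_i\nu_j\le\delta$, the claim gives hypothesis (a). Hypothesis (b) holds by the choice of $\kappa$. Hence Proposition~\ref{p:inertia} applies, with
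\[
y=\frac{\lam(\tau_i)}{\kappa\tau_i}\le\frac{2\mu}{\kappa D}\le\frac2\kappa\,\mu^{19/10}.
\]
As $\mu\to0$ with $a$ and $\kappa$ fixed, we have $\theta\to0$ and $y^{1/4}=o(\theta)$, uniformly in $i$, $j$ and $\al$. By \eqref{eq:inertia}, for $t\in[\tau_i,\tau_{i+1}]$,
\[
\frac{\lam(t)}{\lam(\tau_i)}=1+O(\theta),\qquad\frac{\tau_i\,b(t)}{\lam(\tau_i)}=x_i+o(\theta).
\]
These bounds give the first two properties at index $i+1$. They also give
\[
x_{i+1}=(1+2\kappa)x_i+o(\theta).
\]
So $x_{i+1}(I_i)\supset[-\theta,\theta]$, and we can choose $I_{i+1}\subset I_i$ as required.

After finitely many steps $s_j+\nu_j\tau_i>T_1$. Any $\al\in I_i$ then gives $T_+(\bs u_0^{j,\al})>T_1$.
\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Consider the following statement, in which the data may lie in any sector.
\begin{quote}
$\mathrm A(E_0)$: if $\E(\bs u_0)<E_0$, $0<s<T_+(\bs u_0)$ and $T_1<\infty$, then there are data arbitrarily close to $\bs u_0$, and equal to $\bs u_0$ on $(0,s)$, with $T_+>T_1$.
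\end{quote}
By Theorem~\ref{t:sr}, solutions with energy below $\E(\bs Q)$ are global. So $\mathrm A(\E(\bs Q))$ holds. We show that $\mathrm A(E_0)$ implies $\mathrm A(E_0+\E(\bs Q))$.

Let $\E(\bs u_0)<E_0+\E(\bs Q)$. We may assume that $T_+(\bs u_0)<\infty$. By Proposition~\ref{p:collapse}, we may further assume that $\bs u$ blows up with exactly one bubble at a time $T>s$. We may also take $T_1>T$. The radiation satisfies $\E(\bs u^*)<E_0$. Choose $t_0\in(s,T)$ so that $\bs u^*$ is defined on $[t_0,T]$.

Apply $\mathrm A(E_0)$ to $\bs u^*$, with initial time $t_0$. We obtain an arbitrarily small $\bs h\in\HH$, vanishing on $(0,T-t_0)$, such that the solution $\bs z$ with $\bs z(t_0)=\bs u^*(t_0)+\bs h$ exists on $[t_0,T_1+2]$. This last property is open. We can therefore arrange in addition that $\bs z(t_0)$ coincides on $[T-t_0,\infty)$ with a smooth pair.

Consider the solution with data $\bs u(t_0)+\bs h$ at time $t_0$. By \eqref{eq:causal}, it exists on $[t_0,T)$. We claim that it equals
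\[
\bs u+\bs z-\bs u^* .
\]
Indeed, $z=u^*$ for $t+r\le T$, while $u=u^*$ for $t+r\ge T$. So $u+z-u^*$ solves \eqref{eq:wm}. It has the right data and agrees with the solution near the axis, and Lemma~\ref{l:unique} applies.

This solution therefore blows up at time $T$ with one bubble and with radiation $\bs z$. Its data equal $\bs z(t_0)$ on $[T-t_0,\infty)$. Let $\rho=(T-t_0)/2$. Proposition~\ref{p:hold}, with initial time $t_0$, provides a solution $\ti{\bs u}$ on $[t_0,T_1+1]$ such that $\ti{\bs u}(t_0)=\bs u(t_0)$ on $(0,\rho)$ and $\|\ti{\bs u}(t_0)-\bs u(t_0)\|_\HH$ is arbitrarily small. Lemma~\ref{l:pull}, whose constant does not depend on $\ti{\bs u}$, now gives the required data at time zero. Thus $\mathrm A(E_0)$ holds for every $E_0$.

It follows that the open sets $\{T_+>i\}$, $i=1,2,\dots$, are dense in $\HH_{m,n}$. By time reversal, so are the corresponding sets for negative times. The first assertion of the theorem follows from Baire's theorem.

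For the second assertion, note that by openness the perturbation in $\mathrm A(E_0)$ can be taken in $C_c^\infty(s,\infty)^2$. Choose successively $\bs h_i\in C_c^\infty(s+i-1,\infty)^2$ with
\[
\|\bs h_i\|_\HH<2^{-i}\eps,\qquad T_+(\bs u_0+\bs h_1+\dots+\bs h_i)>s+i .
\]
The sum $\bs h=\sum_{i\ge1}\bs h_i$ is locally finite, hence smooth. By \eqref{eq:causal}, $T_+(\bs u_0+\bs h)\ge s+i$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:closure}]
Scattering data have a neighborhood on which $T_+=\infty$. All other data are limits of blow-up data, by Proposition~\ref{p:collapse}. If $m\ne n$, no solution scatters.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:fast}]
Let $\mathcal O_i$ be the set of data in $\HH_{m,n}$ such that $|u(t,r)-m\pi|>1$ for some $t\in(i,T_+)$ and some $r<\phi(t)/i$. This set is open, and it contains all data with $i<T_+<\infty$. Global solutions are dense and do not scatter, so Proposition~\ref{p:collapse} with $s=i$ shows that $\mathcal O_i$ is dense.

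By Theorem~\ref{t:sr}, a global solution satisfies $|u(t,r)-m\pi|\le1$ for $r\le\lam_1(t)/2$ and large $t$. Hence every global solution with data in $\bigcap_i\mathcal O_i$ has $\liminf_{t\to\infty}\lam_1(t)/\phi(t)=0$.
\end{proof}

\end{document}
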